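\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\Aff{\mathbb{A}}
\newcommand\sO{\mathcal{O}}
\newcommand\sA{\mathcal{A}}
\newcommand\sE{\mathcal{E}}
\newcommand\sN{\mathcal{N}}
\newcommand\sU{\mathcal{U}}
\newcommand\GL{\mathrm{GL}}
\newcommand\Fr{\mathrm{Fr}}
\newcommand\pf{\mathrm{pf}}
\newcommand\D{\mathbf{D}}
\newcommand\Sec{\mathbf{S}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
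\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Stacks with non-reductive stabilizers]{Local structure of algebraic stacks with non-reductive stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a quasi-separated algebraic stack with affine stabilizers is,
smooth-locally around any rational point, the quotient of an affine scheme by
the full stabilizer. Neither reductivity nor separatedness of the diagonal is
assumed. This holds for all such stacks in characteristic zero and for regular
stacks of finite type in every characteristic. For singular stacks with affine
diagonal in positive characteristic, it holds after perfection.
\end{abstract}

\maketitle

\section*{Introduction}

An algebraic stack is \emph{basic} if it has the form $[U/\GL_n]$ with $U$
quasi-affine. An example is $BG$, where $G$ is any affine group scheme of finite
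type over a field. We prove that stacks with affine stabilizers have
enough smooth basic charts. All algebraic stacks in this paper are
quasi-separated, but their diagonals need not be separated.

\begin{theoremalpha}\label{T:main}
Let $\Lambda$ be a field or $\ZZ$, and let $B$ be a basic stack of finite type
over $\Lambda$. Let $Y$ be a quasi-compact algebraic stack over $B$ with affine
stabilizers. Assume that
\begin{enumerate}[\upshape(a)]
\item $B$ has finite cohomological dimension, or
\item $Y$ is regular and of finite type over $\Lambda$.
\end{enumerate}
Then every $B$-morphism $T\to Y$, with $T$ affine over $B$, factors as
$T\to W\to Y$, where $W$ is affine over $B$ and smooth over $Y$.
\end{theoremalpha}

Condition (a) always holds over a field of characteristic
zero~\cite[Thm.~1.4.2]{DG}. For $B=BG$, the theorem says that an equivariant
morphism from an affine scheme factors through a \emph{smooth} equivariant
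morphism from an affine scheme. It has a local and a global consequence.

\begin{corollaryalpha}[Local structure]\label{C:local}
Let $X$ be an algebraic stack with affine stabilizers over a field $k$. Assume
that $k$ has characteristic zero, or that $X$ is regular and locally of finite
type over $k$. Let $x\in X(k)$, and let $G$ be any closed subgroup scheme of the
stabilizer $G_x$. Then there are an affine $G$-scheme $\Spec A$, a fixed
$k$-point $w$, and a smooth morphism
\[
([\Spec A/G],w)\to (X,x)
\]
that induces the inclusion $G\subseteq G_x$ on stabilizers.
\end{corollaryalpha}
\begin{proof}
Replace $X$ by a quasi-compact open neighborhood of $x$. Apply
Theorem~\ref{T:main} with $T=B=BG$ and $Y=X\times_k BG$, which is smooth over
$X$. The section $BG\to W$ is the fixed point.
\end{proof}

For \emph{linearly reductive} $G$, such charts were constructed by Alper, Hall
and Rydh~\cite{AHR-Luna,AHR-local}, and extended to non-noetherian stacks
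in~\cite{AHHR} by means of Rydh's absolute noetherian
approximation~\cite{Rydh-abs}. Their charts are \'etale when $G=G_x$. For
non-reductive $G_x$ one cannot ask for this, even if $X$ is smooth and
$G_x=\mathbb{G}_a$~\cite[Ex.~1.4]{AHR-Luna}. Their method deforms $BG$ to all
orders and then uses coherent completeness, Tannaka duality and Artin
algebraization. It depends on linear reductivity, and our proof uses none of
these steps.

\begin{corollaryalpha}\label{C:global}
Let $X$ be a quasi-compact algebraic stack. Assume that $X$ is defined over
$\QQ$, or that $X$ is regular and of finite type over a field or over $\ZZ$.
Then these conditions are equivalent:
\begin{enumerate}[\upshape(i)]
\item $X$ has affine stabilizers.
\item There is a smooth morphism $W\to X$, with $W$ basic, to which every
residual gerbe of $X$ lifts.
\end{enumerate}
If they hold, then every morphism from a basic stack to $X$ factors through a
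smooth morphism from a basic stack.
\end{corollaryalpha}
\begin{proof}
Assume (i), and let $\Lambda$ be the given base ring. Let $T\to X$ be a morphism
with $T$ basic. Then $T$ is a quasi-compact open substack of a stack that is
affine over $B\GL_n$. It is thus the non-vanishing locus of a section of a
representation $V$ of $\GL_n$. Hence $T$ is affine over the smooth
$\Lambda$-stack $B=[(V\smallsetminus 0)/\GL_n]$. Theorem~\ref{T:main} for
$Y=X\times_\Lambda B$ gives the last assertion. For (ii), take $T$ to be the
disjoint union of the strata of a finite stratification of $X$ by basic
stacks~\cite[Prop.~8.2]{HR-Tannaka}. Conversely, (ii) makes every stabilizer of
$X$ a subgroup of a stabilizer of $W$.
\end{proof}

We do not prove Corollary~\ref{C:local} for singular stacks in positive
characteristic. For stacks with affine diagonal we prove it up to perfection.
Following~\cite[App.~A]{Zhu}, call a morphism \emph{perfectly smooth} if,
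smooth-locally on source and target, its perfection is the perfection of a
smooth morphism.

\begin{theoremalpha}\label{T:perfect}
Let $X$ be an algebraic stack with affine diagonal, locally of finite type over a
field $k$ of characteristic $p>0$. Let $x\in X(k)$, and let $G\subseteq G_x$ be
a closed subgroup scheme. Then there are an affine $G$-scheme $\Spec A$ of finite
type, a fixed $k$-point $w$, and a perfectly smooth morphism
$([\Spec A/G],w)\to (X,x)$ that induces the inclusion $G\subseteq G_x$.
\end{theoremalpha}

\subsection*{Outline of the proof of the main theorem}
By Totaro and Gross~\cite{Totaro,Gross}, a stack with affine stabilizers is basic
if it has enough vector bundles. This suggests forcing a coherent sheaf $M$ to be
a quotient of a vector bundle $E$, by passing to the moduli of surjections
$E\to M$. That functor is formally smooth, but it is not an algebraic stack
unless $M$ is close to being locally free. We use it anyway, and call an iterate
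of such constructions a \emph{linear tower}.

The first key step is in Section~\ref{S:towers}. Suppose that a linear tower
$F\to Y$ factors through a stack $A$ that is affine over $B$. The morphism
$A\to Y$ need not be flat. But $A$ has enough vector bundles, so $F\times_Y A$
has a formally smooth algebraic chart. Restricting this chart to the graph of
$F\to A$ gives a stack that is both algebraic and formally smooth over $Y$.

It remains to find $A$. In Section~\ref{S:saturated} we build an infinite linear
tower $F$ over which enough sheaves are generated by vector bundles from $B$.
In Section~\ref{S:hull} we prove that subsheaves descend from $F$ to its affine
hull over $B$. The second key step, in Section~\ref{S:factor}, is that the
morphism $F\to Y$ also descends to the affine hull. This is easy over strata
with affine diagonal, and the strata are glued by dilatations. Finally,
\cite{Rydh-abs} removes the finiteness hypotheses on $Y$.

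\subsection*{Further results}
Theorem~\ref{T:perfect} is proved in Section~\ref{S:perfect} by a variant of the
first key step. In Section~\ref{S:applications} we deduce, for non-reductive
groups, a smooth version of Sumihiro's theorem and the existence of equivariant
versal deformations.


\section{Linear towers}\label{S:towers}

Until the proof of Theorem~\ref{T:main} at the end of Section~\ref{S:factor}, we
keep its notation and assume in addition that $Y$ and $T$ are of finite type
over $\Lambda$. A stack is \emph{$B$-affine} if it is affine and of finite type
over $B$. The stack $B$ has affine diagonal and the resolution
property~\cite{Thomason}. The letters $E$ and $V$ always denote vector bundles on
$B$, or their pull-backs.

A \emph{higher stack} is an \'etale sheaf of $\infty$-groupoids on the category
of ordinary $\Lambda$-algebras. For a higher stack $F$, let $\D(F)$ be the limit
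of the derived $\infty$-categories $\D(R)$ over all $\Spec R\to F$. A complex
$M\in\D(F)$ is connective (that is, in $\D^{\leq 0}$), pseudo-coherent or perfect
if every $M_R$ is. A map of connective complexes is \emph{surjective} if it is
surjective on $H^0$. For connective $M$, let $\Sec(M)\to F$ be the higher stack
of sections of $M$. Its fiber over an $R$-point of $F$ is the space of maps
$R\to M_R$. For a vector bundle, this is the total space.

A morphism $F'\to F$ is \emph{formally smooth} if
$F'(R)\to F'(R/I)\times_{F(R/I)}F(R)$ is surjective on $\pi_0$ whenever $I^2=0$.
The morphism $\Sec(M)\to F$ is formally smooth, because
$H^0(M_R)\to H^0(M_{R/I})$ is surjective. If $M'\to M$ is surjective with fiber
$M''$, then the base change of $\Sec(M')\to\Sec(M)$ to any affine scheme
$\Spec R$ is isomorphic to $\Sec(M''_R)$. So this morphism is formally smooth too.

\begin{definition}
A complex is \emph{admissible} if it is connective and pseudo-coherent, and, when
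we work under hypothesis (b), perfect. A \emph{linear tower} is a finite
composition of morphisms $F'\to F$, each of which is either smooth and
quasi-affine, or of the form $\Sec(M)\to F$ with $M$ admissible.
\end{definition}

Linear towers are formally smooth and stable under base change.

\begin{lemma}\label{L:bundles}
Let $W$ be $B$-affine. Let $M\in\D(W)$ be connective with coherent cohomology,
and assume that $M$ is bounded or that $B$ has finite cohomological dimension.
\begin{enumerate}[\upshape(i)]
\item If $N$ is quasi-coherent and $j>0$, then every class in $\Ext^j_W(E,N)$ is
killed by a surjection $E'\to E$ of vector bundles on $B$.
\item There is a surjection $E\to M$.
\item If $M\to\sO_W$ is surjective, then there is a surjection
$\epsilon\colon V\to\sO_B$ whose pull-back to $W$ factors through $M$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By pushing $N$ forward, we may assume that $W=B$. Embed $N$ in $N'=p_*p^*N$,
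where $p$ is a smooth presentation by an affine scheme. Then
$\Ext^{>0}(E,N')=0$, so the class comes from $\Ext^{j-1}(E,N'/N)$. If $j>1$, use
induction. If $j=1$, choose $E'\to E\times_{N'/N}N'$ that is surjective onto $E$.

(ii) Choose a surjection $E\to H^0(M)$ and lift it through the tower
$M=\varprojlim\tau^{\geq -i}M$. The obstructions lie in $\Ext^{i+1}(E,H^{-i}M)$.
These groups vanish for $i$ beyond a bound that is independent of $E$. The
remaining obstructions are killed one at a time by (i).

(iii) By (ii) we may assume that $M=E$. Let $g\colon W\to B$ be the structure
map. Then $g_*E\to g_*\sO_W$ is surjective. Choose
$V\to g_*E\times_{g_*\sO_W}\sO_B$ that is surjective onto $\sO_B$.
\end{proof}

\begin{lemma}\label{L:lift-section}
Let $T\to W$ be a morphism of $B$-affine stacks. Let $M\in\D(W)$ be admissible,
and let $s$ be a section of $M_T$. Then there are a vector bundle $\sE$ on $W$
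and a surjection $\sE\to M$ such that $s$ lifts to $\sE_T$.
\end{lemma}
\begin{proof}
We first reduce to the case where $M$ is perfect. Under hypothesis (a), repeated
use of Lemma~\ref{L:bundles}(ii) gives a surjection $K\to M$ from a connective
perfect complex, whose cone lies in $\D^{\leq -n}$ for any prescribed $n$. Since
$T$ has finite cohomological dimension, $s$ lifts to $K_T$ when $n$ is large.

So let $M$ be perfect with Tor-amplitude in $[-n,0]$. If $n=0$, take $\sE=M$.
Otherwise choose a surjection $E\to M$, with fiber $M_1$. By
Lemma~\ref{L:bundles}(iii) for $E_T\times_{M_T}\sO_T$, there is a surjection
$\epsilon\colon V\to\sO_B$ such that $s\epsilon$ lifts to a map $V_T\to E_T$. Put
\[
M'=M\times_{V^\vee\otimes M}(V^\vee\otimes E),
\]
where $M\to V^\vee\otimes M$ is induced by $\epsilon$. Then $s$ lifts to $M'_T$.
The fiber of $M'\to M$ is $V^\vee\otimes M_1$, so $M'$ is connective and
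$M'\to M$ is surjective. Moreover, $M'$ is the fiber of
$V^\vee\otimes E\to(\ker\epsilon)^\vee\otimes M$. It therefore has Tor-amplitude
in $[-n+1,0]$, and we conclude by induction.
\end{proof}

The next lemma is an equivariant form of Jouanolou's trick~\cite{Jouanolou}.

\begin{lemma}\label{L:make-affine}
Let $W$ be quasi-affine and of finite type over $B$, and let $T$ be $B$-affine.
Every $B$-morphism $T\to W$ factors through a smooth morphism $W'\to W$ with $W'$
$B$-affine.
\end{lemma}
\begin{proof}
Write $W$ as the locus in a $B$-affine stack $\overline{W}$ where some map
$E\to\sO$ is surjective. Choose $\epsilon\colon V\to\sO_B$ as in
Lemma~\ref{L:bundles}(iii) for $E_T\to\sO_T$. Let $W'\to\overline{W}$ be the
affine morphism that parametrizes lifts $V\to E$ of $\epsilon$. It lands in $W$,
and over $W$ it is a torsor under a vector bundle. By construction $T$ lifts to
$W'$.
\end{proof}

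\begin{proposition}\label{P:smoothing}
Let $F\to Y$ be a linear tower, and let $t\colon T\to F$ be a lift of $T\to Y$.
Suppose that there is a $Y$-morphism $a\colon F\to A$, where $A$ is a stack over
$Y$ that is $B$-affine. Then the conclusion of Theorem~\ref{T:main} holds.
\end{proposition}
\begin{proof}
Consider the linear tower $F\times_Y A\to A$ and the morphism
$(t,at)\colon T\to F\times_Y A$. We claim that $(t,at)$ factors through a
formally smooth morphism $W'\to F\times_Y A$ with $W'$ $B$-affine.

We go up the tower, starting from $A$ itself. Given such a $W'$ at one stage,
pull the next step back to $W'$. If that step is smooth and quasi-affine, apply
Lemma~\ref{L:make-affine}. If it is $\Sec(M)$, take $\Sec(\sE)$ with $\sE$ as in
Lemma~\ref{L:lift-section}. This proves the claim.

Now pull back along the graph of $a$:
\[
W=W'\times_{F\times_Y A}F=W'\times_{A\times_Y A}A.
\]
Then $T$ lifts to $W$. By the first description, $W\to F\to Y$ is formally
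smooth. The morphism $A\to Y$ is representable, because $A\to B$ is. Its diagonal
is thus a monomorphism of finite type, hence quasi-affine by Zariski's main
theorem. By the second description, $W$ is algebraic, quasi-affine and of finite
type over $B$. So $W\to Y$ is smooth, and Lemma~\ref{L:make-affine} finishes the
proof.
\end{proof}


\section{Saturated towers}\label{S:saturated}

We present linear towers by affine schemes, in the spirit of~\cite{Pridham}, and
then construct the infinite tower used in the proof.

\subsection{Presentations}
Call a morphism \emph{elementary} if its base change to every affine scheme is
either smooth and quasi-affine, or of the form $\Sec(M)$ with $M$ connective and
pseudo-coherent. Call a finite composition of elementary morphisms
\emph{pseudo-smooth}. These morphisms are formally smooth and stable under base
change. Call a morphism \emph{split} if it is surjective on isomorphism classes
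of $R$-points for every $R$.

\begin{lemma}\label{L:split-cover}
Let $F\to S$ be pseudo-smooth, with $S$ an affine scheme of finite type. There is
a split pseudo-smooth morphism $H\to F$ with $H$ an affine scheme of finite type.
The composition $H\to S$ is smooth.
\end{lemma}
\begin{proof}
By induction we may assume that $F\to S$ is elementary. If $F=\Sec(M)$, use a
surjection $\sO^n\to M$. Otherwise $F$ is the complement of $V(g_1,\dots,g_r)$ in
an affine scheme, and we take $H=\{\sum g_iz_i=1\}$. The morphism $H\to S$ is
formally smooth and of finite type.
\end{proof}

For a semi-simplicial object $H_\bullet$ over $F$, let $M_k$ be its $k$th
matching object over $F$. Thus $M_0=F$ and $M_1=H_0\times_F H_0$. Recall that
$H_\bullet$ is a \emph{hypercover} if every $H_k\to M_k$ is an epimorphism of
\'etale sheaves. In that case $\D(F)=\varprojlim\D(H_k)$
\cite[\S A.5, \S D.6.3]{SAG}. Moreover, a section over $F$ of a representable
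morphism is the same as a section over $H_0$ whose two pull-backs to $H_1$ agree.

\begin{lemma}\label{L:hypercovers}
Let $Y=F^0\leftarrow F^1\leftarrow\cdots$ be pseudo-smooth morphisms, with limit
$F$. One can successively choose compatible hypercovers $H^n_\bullet\to F^n$ by
affine schemes of finite type such that:
\begin{enumerate}[\upshape(i)]
\item the face maps of $H^n_\bullet$ and the maps $H^{n+1}_k\to H^n_k$ are
smooth;
\item $H_\bullet=\varprojlim_n H^n_\bullet$ is a hypercover of $F$, and
$H_0\to H^n_0\times_{F^n}F$ is split for every $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $H^0_\bullet$ with every $H^0_k\to M^0_k$ smooth and surjective. Given
$H^n_\bullet$, we choose, by induction on $k$, split pseudo-smooth morphisms
\begin{equation}\label{E:matching}
H^{n+1}_k\to H^n_k\times_{M^n_k}M^{n+1}_k.
\end{equation}
To do so, attach the simplices of $\partial\Delta^k$ one at a time. This writes
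$M^{n+1}_k\to M^n_k$ as a composition of base changes of $F^{n+1}\to F^n$ and of
the maps~\eqref{E:matching} in lower degrees. So the target
of~\eqref{E:matching} is pseudo-smooth over $H^n_k$, and
Lemma~\ref{L:split-cover} applies. It also shows that $H^{n+1}_k\to H^n_k$ is
smooth.

By induction on $n$, the maps $H^n_k\to M^n_k$ are formally smooth epimorphisms.
The face maps are compositions of base changes of these, so they are smooth.
Finally, $H_k\to H^n_k\times_{M^n_k}M_k$ is the limit of a sequence of base
changes of the maps~\eqref{E:matching}. It is therefore split, which gives (ii).
\end{proof}

In particular, $H_0\to H^n_0$ is flat, and the two face maps $H_1\to H_0$ are
limits of smooth affine morphisms.

Let $N$ be a quasi-coherent sheaf on an algebraic stack that receives a morphism
from $F$. A submodule of $N_{H_0}$ is \emph{invariant} if its two pull-backs to
$N_{H_1}$ are equal. We use the same word for subschemes, and at the finite
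levels $F^n$.

\subsection{Saturation}

\begin{proposition}\label{P:saturated}
Assume that $\Lambda$ is countable. There are linear towers
$Y=F^0\leftarrow F^1\leftarrow\cdots$, with hypercovers as in
Lemma~\ref{L:hypercovers} and compatible lifts $T\to F^n$, such that:
\begin{enumerate}[\upshape(S1)]
\item Every coherent sheaf on $Y$ becomes a quotient of some $E$ over some $F^m$.
\item For every invariant submodule $K\subseteq V_{H^n_0}$, there are $m\geq n$
and a map $E\to V$ over $F^m$ whose image over $H^m_0$ is generated by $K$.
\item For every surjection $E\to\sO$ over $F^n$, there are $m\geq n$ and a
surjection $V\to\sO_B$ whose pull-back to $F^m$ factors through $E$.
\end{enumerate}
\end{proposition}
\begin{proof}
Up to isomorphism, each $F^n$ gives rise to countably many requirements. By a
diagonal enumeration, it is enough to show that any one of them can be met by
extending a given $(F^m,\,T\to F^m)$ by one linear tower.

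Consider $K$ as in (S2). Its pull-backs to $H^n_k$ along the $k+1$ vertex maps
all agree. Since the face maps are flat, they define an object $K\in\D(F^n)$
with a map $K\to V$. This complex is admissible. Indeed, it is a coherent sheaf
on $H^n_0$, and under hypothesis (b) the scheme $H^n_0$ is regular, being smooth
over $Y$. A coherent sheaf $K$ on $Y$ is admissible for the same reason.

In both cases, choose a surjection $E_T\to K_T$ by Lemma~\ref{L:bundles}(ii).
Let $F^{m+1}$ be the open substack of $\Sec(E^\vee\otimes K_{F^m})$ where the
universal map $E\to K$ is surjective. Then $T$ lifts to $F^{m+1}$, and the
requirement in (S1) or (S2) is met.

For (S3), choose $\epsilon\colon V\to\sO_B$ by applying
Lemma~\ref{L:bundles}(iii) on $T$. Let $F^{m+1}\to F^m$ parametrize lifts
$V\to E$ of $\epsilon$. This is a torsor under a vector bundle, and $T$ lifts to
it.
\end{proof}

In the next two sections we fix such a sequence, and put $F=\varprojlim F^n$.


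\section{Descent to the affine hull}\label{S:hull}

From now on, pull-backs of sheaves are underived. The morphisms $H_k\to B$ are
affine. Let $A_\infty$ be the relative spectrum over $B$ of the equalizer of the
direct images of $\sO_{H_0}$ and $\sO_{H_1}$. There is a natural morphism
$F\to A_\infty$, and
\[
\Hom_{A_\infty}(E,V)=\Hom_F(E,V)=\varinjlim_n\Hom_{F^n}(E,V).
\]
Let $h\colon H_0\to A_\infty$ be the induced affine morphism.

\begin{proposition}\label{P:hull}
The morphism $h$ is faithfully flat. If $M$ is quasi-coherent on $A_\infty$, then
every invariant submodule $\sN\subseteq h^*M$ equals $h^*N$ for a unique
$N\subseteq M$.
\end{proposition}
\begin{proof}
We first show that $\sN$ is generated by a subsheaf of $M$. Choose a surjection
$\bigoplus V_i\to M$. The preimage of $\sN$ is invariant, and so are its
intersections with finite subsums, because the face maps are flat. So we may
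assume that $M=V$.

By invariance and \'etale descent, $\sN$ defines a submodule $\sN_S\subseteq V_S$
for every affine scheme $S\to F$, and $V_S/\sN_S$ commutes with base change. Now
let $S\to F^n$ be an affine scheme of finite type. Iterating
Lemma~\ref{L:split-cover} gives a split morphism $S^\infty\to S\times_{F^n}F$
with $S^\infty$ affine. Define a module over $\Gamma(S,\sO)$ by
\[
K(S)=\ker\bigl(V_S\to V_{S^\infty}/\sN_{S^\infty}\bigr).
\]
It does not depend on $S^\infty$, since any two choices factor through each
other. If $S'\to S$ is flat, then $S^\infty\times_S S'$ is a valid choice for
$S'$, so $K(S')$ is the pull-back of $K(S)$. Hence $K(H^n_0)$ is invariant.

For $S=H^n_0$ we may take $S^\infty=H_0$. Thus $K(H^n_0)$ is the preimage of
$\sN$, and as $n$ varies these modules generate $\sN$. By (S2), each of them is
generated over $H_0$ by a map $E\to V$ defined on $A_\infty$. So $\sN$ is
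generated by a subsheaf of $V$.

Next we prove flatness. Let $N\subseteq V$ be a subsheaf on $A_\infty$. The
kernel of $h^*N\to h^*V$ is invariant, so it is generated by some
$N'\subseteq N$. But $V\to h_*h^*V$ is injective by the definition of $A_\infty$.
So $N'=0$, and $\Tor_1(V/N,h_*\sO)=0$. Passing to colimits, we get
$\Tor_1(M,h_*\sO)=0$ for all quasi-coherent $M$. Taking for $M$ the direct images
of modules on an affine smooth presentation of $A_\infty$ shows that $h$ is flat.

Finally, let $J\subseteq\sO_{A_\infty}$ be an ideal that generates $\sO_{H_0}$.
Choose $E\to J$ such that $E\to\sO$ is surjective on $H_0$. This map is defined
and surjective over some $F^n$. By (S3) it is surjective on $A_\infty$, so
$J=\sO$. Now let $q\colon\Spec\kappa\to A_\infty$ be a field-valued point, and
let $J$ be the kernel of $\sO\to q_*\kappa$. Then
$0\neq h^*(\sO/J)\subseteq h^*q_*\kappa$, so the fiber of $h$ over $q$ is not
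empty. Thus $h$ is faithfully flat, and the remaining claims follow.
\end{proof}

For an affine scheme $S=\Spec R$ over $A_\infty$, write $F_R$ and $H_{k,R}$ for
the base changes of $F$ and $H_k$. Then $H_{\bullet,R}$ is a hypercover of $F_R$
by affine schemes that are flat over $R$, and $H_{0,R}$ is faithfully flat.

\begin{corollary}\label{C:descent}
Let $\Spec R\to A_\infty$ be any morphism.
\begin{enumerate}[\upshape(i)]
\item For every $R$-module $M$, every invariant submodule of
$M\otimes_R\sO_{H_{0,R}}$ descends to an $R$-submodule of $M$.
\item $\Gamma(F_R,\sO)=R$.
\item Every quasi-compact immersion $\sU\to\Aff^r\times F_R$ is the pull-back of
a quasi-affine subscheme of $\Aff^r_R$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (i), apply Proposition~\ref{P:hull} to the direct image of $M$ on $A_\infty$.
The resulting subsheaf is an $R$-submodule by faithful flatness.

For (ii), let $v\in\Gamma(F_R,\sO)$. The submodule generated by $(1,v)$ descends
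to some $N\subseteq R^2$. The first projection $N\to R$ is an isomorphism by
faithful flatness. So $v\in R$.

For (iii), the schematic closure of $\sU$ over $H_{0,R}$ is invariant, because
the face maps are flat. The complement of $\sU$ in this closure, with its reduced
structure, is also invariant, because the face maps are limits of smooth maps.
Both descend by (i).
\end{proof}


\section{Factorization through the affine hull}\label{S:factor}

In this section, $\Spec R\to A_\infty$ is of finite presentation. A morphism
$\sU\to F_R$ \emph{has local sections} if it has a section over $F_{R'}$ for some
faithfully flat \'etale $R$-algebra $R'$. The following lemma plays the role of
Elkik's approximation theorem~\cite{Elkik}. Its proof uses dilatations as
in~\cite[\S3.2]{BLR}.

\begin{lemma}\label{L:gluing}
Let $\sU\to F_R$ be representable by algebraic spaces, smooth, surjective and of
finite presentation. Let $f\in R$. Assume that
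\begin{enumerate}[\upshape(i)]
\item over $R_f$, it is the pull-back of a quasi-affine $R_f$-scheme $Q$, and
\item over $R/f^N$, it has local sections for every $N$.
\end{enumerate}
Then $\sU\to F_R$ has local sections.
\end{lemma}
\begin{proof}
By faithfully flat descent, $Q$ is smooth and surjective over $R_f$. So we only
need sections near $V(f)$.

\emph{Choice of $N$.} The scheme $H_{0,R}$ and the function $f$ come by flat base
change from a scheme of finite type over some $H^n_0$. So the $f$-power torsion
of $\Gamma(H_{0,R},\sO)$, and hence that of its subring $R$, is killed by some
$f^e$. Let $\overline{R}$ be the quotient of $R$ by its $f$-power torsion. Put
$H=H_{0,\overline{R}}$, and let $P\to H$ be the pull-back of $\sU$.

The open subspace $P_f$ is quasi-affine. There are therefore functions
$y_1,\dots,y_r\in\Gamma(P,\sO)$ and an integer $c$ such that
$f^c\Omega_{P/H}\subseteq\sum\sO_P\,dy_i$. The constants $e$ and $c$ remain valid
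after \'etale base change on $R$. Fix $N>\max(c,e)$. \'Etale $R/f^N$-algebras lift
to \'etale $R$-algebras, so by (ii) we may assume that $\sU$ has a section
$\sigma$ over $F_{R/f^N}$.

\emph{The dilatation.} There is a smooth, finitely presented algebraic space
$P^\sigma\to H$ whose points in $H$-schemes without $f$-torsion are the points of
$P$ congruent to $\sigma$ modulo $f^N$. Such a space is unique and commutes with
flat base change, so we may construct it \'etale-locally on $H$ near $V(f)$.

There $\sigma$ lifts to a section $s$ of an affine \'etale $P'\to P$, and we can
choose an \'etale map $z\colon P'\to\Aff^d_H$ with $z^{-1}(0)=s$. Let $P''$ be
the pull-back of $P'$ along the map $\Aff^d_H\to\Aff^d_H$ given by $z=f^Nw$. Then
$P^\sigma$ is obtained by gluing $P''$ to $P_f$ along the \'etale map
$P''_f\to P_f$. Indeed, a point of $P$ congruent to $\sigma$ lifts, on an \'etale
neighborhood of $V(f)$, to a point of $P'$ congruent to $s$, and this lift is
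unique near $V(f)$. Modulo $f$, the space $P^\sigma$ is the affine space with
coordinates $w_1,\dots,w_d$.

\emph{The dilatation is quasi-affine.} Keep this local notation. By the choice of
$c$, there are $\sO_H$-linear combinations $g_j$ of the functions $y_i-y_i(s)$
such that $g_j\equiv f^cz_j$ modulo $(z)^2$ on $P'$. On $P''$ this gives
\[
g_j\equiv f^{N+c}w_j \pmod{f^{2N}}.
\]
So $g_j/f^{N+c}$ is a global function on $P^\sigma$, and it is congruent to $w_j$
modulo $f$.

Return to the global situation, and put $\sA=\Gamma(P^\sigma,\sO)$. By flat base
change and the preceding computation, the injection
$\sA/f\sA\to\Gamma(P^\sigma,\sO/f)$ is surjective. So $P^\sigma\to\Spec\sA$ is an
isomorphism over $V(f)$. It is an open immersion over the complement of $V(f)$.
Being of finite type, it is a monomorphism, and hence quasi-affine. Thus
$P^\sigma$ is a quasi-affine scheme, and is open in $\Spec\sA$.

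\emph{Descent.} Since $\sigma$ is defined over $F_{R/f^N}$, the submodule
\[
\sA\subseteq\Gamma(P_f,\sO)=\Gamma(Q,\sO)\otimes_{\overline{R}}\Gamma(H,\sO)
\]
is invariant. By Corollary~\ref{C:descent}(i) it descends to an
$\overline{R}$-subalgebra $C\subseteq\Gamma(Q,\sO)$. The open subscheme
$P^\sigma\subseteq\Spec\sA$ is the preimage of $Q^\sigma=V(f)\cup Q\subseteq
\Spec C$. By faithfully flat descent, $Q^\sigma$ is open, and it is smooth and
surjective over $\overline{R}$.

The two pull-backs to $H_{1,\overline{R}}$ of the isomorphism
$Q^\sigma\times_{\overline{R}}H\cong P^\sigma$ agree where $f\neq 0$. They are
maps between separated schemes without $f$-torsion, so they agree. We obtain a
morphism $Q^\sigma\times_{\overline{R}}F_{\overline{R}}\to\sU$ that is congruent
to $\sigma$ modulo $f^N$. After an \'etale covering of $\Spec R$, the scheme
$Q^\sigma$ has an $\overline{R}$-point. This gives a section $\tau$ of $\sU$ over
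$F_{\overline{R}}$ with $\tau\equiv\sigma$ modulo $f^N$.

Since $N\geq e$, we have $R=\overline{R}\times_{\overline{R}/f^N}R/f^N$. This
identity is preserved by the flat base changes to $H_{0,R}$ and $H_{1,R}$. The
corresponding squares of closed immersions are pushouts of algebraic spaces, see
for instance~\cite[Thm.~1.8]{AHHR}. So $\tau$ and $\sigma$ glue to a section over
$F_R$.
\end{proof}

\begin{proposition}\label{P:local-sections}
Let $z\colon F_R\to Z$ be either the natural morphism to $Z=Y$, or any morphism
to an algebraic space $Z$ of finite type over $\Lambda$. Let $U\to Z$ be a smooth
presentation with $U$ affine. Then $\sU=F_R\times_Z U\to F_R$ has local sections.
\end{proposition}
\begin{proof}
Choose closed substacks $Z=Z_0\supseteq\dots\supseteq Z_l=\emptyset$ such that
the strata $Z_{j-1}\smallsetminus Z_j$ have affine diagonal in the first
case~\cite[Prop.~8.2]{HR-Tannaka}, and are affine schemes in the second case.
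This is the only place where affine stabilizers are used.

Suppose first that $z$ factors through an infinitesimal neighborhood $Z'$ of a
stratum. Then $Z'$ also has affine diagonal, respectively is affine. The scheme
$U\times_Z Z'$ is quasi-affine, hence quasi-affine over $Z'$. It therefore admits
an immersion into $\Spec_{Z'}\Sym(M)$ for some coherent sheaf $M$.

The sheaf $z^*M$ is generated by finitely many global sections. This is clear if
$Z'$ is affine. In the first case it follows from (S1), since $M$ extends to a
coherent sheaf on $Y$. So $\sU$ admits a quasi-compact immersion into
$\Aff^r\times F_R$. By Corollary~\ref{C:descent}(iii), it is the pull-back of a
quasi-affine $R$-scheme.

In general, Corollary~\ref{C:descent}(i) shows that $z^{-1}(Z_j)$ is defined by a
finitely generated ideal $I_j\subseteq R$. Let $f_1,\dots,f_m$ be a list of
generators of $I_1$, followed by generators of $I_2$, and so on up to $I_l=R$.
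For exponents $n_1,\dots,n_i\geq 1$, put $R_i=R/(f_1^{n_1},\dots,f_i^{n_i})$.

If $f_i$ is one of the generators of $I_j$, then in $R_{i-1}[1/f_i]$ the ideal
$I_{j-1}$ is nilpotent and $I_j$ is the unit ideal. By the special case,
hypothesis (i) of Lemma~\ref{L:gluing} holds for $(R_{i-1},f_i)$. We have
$R_m=0$. By descending induction on $i$, the lemma shows that $\sU$ has local
sections over $R_i$ for all choices of exponents. The case $i=0$ is the claim.
\end{proof}

\begin{theorem}\label{T:factor}
For $n$ large, there are a stack $A$ over $Y$ that is $B$-affine and a
$Y$-morphism $F^n\to A$.
\end{theorem}
\begin{proof}
Let $Z$ be an algebraic space of finite type. We claim that $Z(R)\to Z(F_R)$ is
bijective. It is injective because $H_{0,R}$ is faithfully flat over $R$. By
Proposition~\ref{P:local-sections}, a morphism $F_R\to Z$ factors through an
affine scheme, \'etale-locally on $\Spec R$. It then descends by
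Corollary~\ref{C:descent}(ii), and the local morphisms glue by injectivity.

Apply this to $U$ and $U\times_Y U$, where $U\to Y$ is an affine smooth
presentation. It follows that $Y(R)\to Y(F_R)$ is fully faithful. The same holds
for $B$. By Proposition~\ref{P:local-sections} and Corollary~\ref{C:descent}(ii),
the natural object of $Y(F_R)$ is in the essential image, \'etale-locally on
$\Spec R$ and hence globally.

Let $\Spec R$ run through the \v{C}ech nerve of an affine smooth presentation of
$A_\infty$. By descent, $F\to Y$ factors through a $B$-morphism $A_\infty\to Y$.
The stack $A_\infty$ is a cofiltered limit of $B$-affine stacks, and $Y\to B$ is
of finite presentation. So $A_\infty\to Y$ factors through a $B$-affine stack
$A$.

We now have a $Y$-morphism $F\to A$. Since $A\to Y$ is representable, this is a
$Y$-morphism $H_0\to A$ whose two pull-backs to $H_1$ agree. Since $A\to Y$ is of
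finite presentation, it comes from such a morphism $H^n_0\to A$ for $n$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Suppose that $\Lambda$ is countable and that $Y$ and $T$ are of finite type. Then
the result follows from Proposition~\ref{P:saturated}, Theorem~\ref{T:factor} and
Proposition~\ref{P:smoothing}.

In general, write $B=B_0\otimes_{\Lambda_0}\Lambda$, where $\Lambda_0$ is $\ZZ$
or a countable subfield and $B_0$ is basic. We find an affine morphism $Y\to Y_0$,
where $Y_0$ is of finite type over $B_0$ and satisfies the hypotheses of the
theorem. In case (a), $B_0$ has finite cohomological dimension by flat base
change, and we approximate $Y\to B_0$ by~\cite[Cor.~C]{Rydh-abs}. A sufficiently
fine approximation has affine stabilizers by~\cite[Thm.~2.8]{HR-groups}. In case
(b), we enlarge $\Lambda_0$ so that $Y=Y_0\otimes_{\Lambda_0}\Lambda$. Then $Y_0$
is regular by flat descent.

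The morphism $T\to Y_0$ factors through a $B_0$-affine stack. By the first case,
it factors through a smooth morphism $W_0\to Y_0$ with $W_0$ affine over $B_0$.
Take $W=W_0\times_{Y_0}Y$. It is affine over $B_0$, and hence over $B$.
\end{proof}


\section{Singular stacks in positive characteristic}\label{S:perfect}

We now prove Theorem~\ref{T:perfect}. We may assume that $X$ is quasi-compact.
Put $T=B=BG$ and $Y=X\times_k BG$, and let $t\colon T\to Y$ be the natural
section. Fix a smooth presentation $u\colon U\to Y$, with $U$ a closed subscheme
of $\Aff^d_k$.

The previous argument fails here because $Lt^*M$ can be unbounded while $BG$ has
infinite cohomological dimension. Lemmas~\ref{L:bundles} and~\ref{L:make-affine}
remain valid as stated. We replace Lemma~\ref{L:lift-section} by a statement that
holds after a power of the absolute Frobenius $\Fr$.

For a coherent sheaf $M$ on $Y$, put $A_M=\Spec_Y\Sym(M^\vee)$. Given
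$y\colon S\to Y$, a section $m$ of $y^*M$ defines a lift
$\iota(m)\colon S\to A_M$ of $y$.

\begin{lemma}\label{L:hull-p}
There are a coherent sheaf $M$ on $Y$ and a section $s$ of $t^*M$ such that
\begin{enumerate}[\upshape(i)]
\item $s$ lifts to a section of $\tau^{\geq -d}Lt^*M$, and
\item $\iota(s)$ factors through an open substack $A\subseteq A_M$ that is
quasi-affine over $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $N$ be a coherent sheaf on $Y$, and choose a surjection $\sO^n_U\to u^*N$.
Since $u$ is affine, $N\times_{u_*u^*N}u_*\sO^n_U$ has a coherent subsheaf $N_1$
that surjects onto $N$. Over $U$, the map $N_1\to N$ factors through a finite
free module. It is therefore induced by a section of $u^*(N_1^\vee\otimes N)$.

Repeat the construction to get $N_2\to N_1$. Smooth-locally, the map
$N_1^\vee\otimes N\to N_2^\vee\otimes N$ factors through
$\mathcal{H}om(N_1,N)$. So the image of our section in $u^*(N_2^\vee\otimes N)$
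descends to a section $\theta$ of $N_2^\vee\otimes N$, and $\theta$ induces the
surjection $N_2\to N$.

Choose a surjection $E\to\tau^{\geq -d}Lt^*N_2$ by Lemma~\ref{L:bundles}(ii). It
gives a section $s_N$ of $t^*M_N$, where $M_N=E^\vee\otimes N_2$, and $s_N$
satisfies (i). Over $A_{M_N}$, contracting $\theta$ with the tautological map
$E\otimes N_2^\vee\to\sO$ gives a map $E\to N$. This map is surjective along
$\iota(s_N)$.

Take the product over $Y$ of the $A_{M_N}$, for all $N$ up to isomorphism, and
let $Z$ be its pull-back along $\Spec k\to BG$. The sections $s_N$ define a point
$z\in Z(k)$. Since $Z$ is affine over $Y$, every quasi-coherent sheaf on $Z$ is a
quotient of a sum of sheaves $N_Z$. It is thus generated at $z$ by global
sections.

Apply this to the annihilator of the cokernel of $E_Z\to N_Z$. It shows that
$N_Z$ is globally generated on $Z_b$ for some function $b$ with $b(z)\neq 0$.
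Hence every quasi-coherent sheaf on $\varprojlim_{b(z)\neq 0}Z_b$ is globally
generated. This limit is quasi-affine by~\cite[Thm.~A]{Gross}.
By~\cite[Thm.~C]{Rydh-approx}, we may replace the product by a finite subproduct
and find $b$ such that $b(z)\neq 0$ and $Z_b$ is quasi-affine. After multiplying
$b$ by another function, $Z_b$ is affine.

Let $M$ and $s$ be the corresponding finite direct sums. Consider the largest
open subscheme of $\Spec\Gamma(Z,\sO)$ over which $Z\to\Spec\Gamma(Z,\sO)$ is an
isomorphism. It is $G$-stable, quasi-compact and contains $z$. Its quotient by
$G$ is the required $A$.
\end{proof}

Write $Z^\pf$ for the restriction of a stack $Z$ to perfect rings. Frobenius acts
on $Z^\pf$ as an automorphism. We use that perfect algebras over a perfect ring
are Tor-independent~\cite[Lem.~3.16]{BS}. In particular, $\Tor$ over
$\Gamma(U^\pf,\sO)$ can be computed over $k[x_1,\dots,x_d]^\pf$, so it vanishes
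in degrees above $d$.

\begin{lemma}\label{L:lift-p}
For some $r\geq 0$, there are a vector bundle $\sE$ on $A$ and a surjection
$\psi\colon\sE\to\Fr^{r*}M_A$ such that $\Fr^{r*}s$ lifts to a section of
$\sE_T$.
\end{lemma}
\begin{proof}
Let $M'$ be the underived pull-back of $M$ to $A^\pf$. The derived restriction of
$M_{Y^\pf}$ to $T^\pf$ lies in degrees $[-d,0]$. By Lemma~\ref{L:hull-p}(i), the
section $s$ lifts to it. So $s$ lifts to a class
\[
\widetilde{s}\in H^0(A^\pf,\,M'\otimes^L\sO_{T^\pf}).
\]

The morphism $T\to A$ is a section of $A\to B$, hence a closed immersion. Choose
$E\to\sO_A$ whose image is its ideal. Let $K$ be the Koszul complex, and put
$K_j=\Fr^{j*}K$. On $A^\pf$ this makes sense for all $j\in\ZZ$. The complex $K_j$
is the derived pull-back of the quotient of $\Sym(E)^\pf$ by the ideal generated
by the $p^j$th powers of local generators of $E$. By Tor-independence,
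$\sO_{T^\pf}=\varinjlim_n K_{-n}$.

The complexes $M'\otimes K_{-n}$ are uniformly bounded. Their cohomology is
computed by the perfection of the \v{C}ech nerve of an affine smooth presentation
of $A$. Therefore
\[
H^0(A^\pf,\,M'\otimes^L\sO_{T^\pf})
=\varinjlim_n\ \varinjlim_{r\geq n}H^0(A,\,\Fr^{r*}M_A\otimes K_{r-n}).
\]
So $\widetilde{s}$ comes from a map $P=K_{r-n}^\vee\to\Fr^{r*}M_A$. The complex
$P_T$ has a section given by its term in degree zero. After increasing $r$, this
section maps to $\Fr^{r*}s$.

The complex $P$ is perfect, with Tor-amplitude in $[0,l]$ for some $l$. If $l>0$,
apply Lemma~\ref{L:bundles} with $A$ in place of $B$. Parts (ii) and (i) give a
vector bundle $\sE'$ and a map $\sE'[-l]\to P$ that is surjective on $H^l$ and
whose composition to $\Fr^{r*}M_A$ is zero. Replace $P$ by the cone of this map,
which has Tor-amplitude in $[0,l-1]$. After $l$ steps, $P$ is a vector bundle.
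Take for $\sE$ its direct sum with any vector bundle that surjects onto
$\Fr^{r*}M_A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:perfect}]
Let $W$ be the stack of pairs $(b,e)$, where $b$ is a point of $A$ and $e$ is a
section of $b^*\sE$, such that
\[
\iota(\psi(e))=\Fr^r(b).
\]
Both sides are lifts to $A_M$ of the same point of $Y$. So $W$ is closed in the
total space of $\sE$, and it is quasi-affine and of finite type over $B$. By
Lemma~\ref{L:lift-p}, the morphism $T\to A$ lifts to $W$.

Choose a surjection $\rho\colon\sO^n_U\to u^*M$. We claim that
$W\times\Aff^n\to Y$ is perfectly smooth. On perfect rings we may use
$a=\Fr^r(b)$ as a coordinate instead of $b$. This changes the morphism to $Y^\pf$
by an automorphism of $Y^\pf$. Then $\psi$ becomes a surjection from a vector
bundle $\sE'$ on $A^\pf$ onto $M_{A^\pf}$, and $W^\pf$ consists of the pairs
$(a,e)$ with $\iota(\psi(e))=a$.

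Work over an affine open subscheme $A'$ of $(A\times_Y U)^\pf$. Choose
$\alpha\colon\sO^n\to\sE'$ and $\beta\colon\sE'\to\sO^n$ with $\psi\alpha=\rho$
and $\rho\beta=\psi$. For $v\in\Aff^n$, put
\[
e'=e-\alpha(v),\qquad v'=v+\beta(e').
\]
This change of coordinates is invertible, and $\rho(v')=\psi(e)$. It identifies
the part of $(W\times\Aff^n)^\pf$ over $A'$ with the space of triples $(a,e',v')$
such that $\iota(\rho(v'))=a$. This space is a vector bundle over the open
subscheme $(\iota\rho)^{-1}(A')$ of $(\Aff^n_U)^\pf$. The claim follows.

Finally, apply Lemma~\ref{L:make-affine} to $T\to W\times\{0\}\subseteq
W\times\Aff^n$, and compose with the smooth morphism $Y\to X$.
\end{proof}


\section{Applications}\label{S:applications}

\subsection{Equivariant affine neighborhoods}
Sumihiro's theorem provides invariant affine open neighborhoods for a torus
acting on a normal variety~\cite{Sumihiro}. \'Etale versions for linearly
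reductive groups are proved in~\cite{AHR-Luna}. In the smooth topology, no
assumption on the affine group is needed.

\begin{corollary}
Let $G$ be an affine group scheme of finite type over a field $k$, acting on a
quasi-compact and quasi-separated algebraic space $Z$. Assume that $k$ has
characteristic zero, or that $Z$ is regular and of finite type. Then every
equivariant morphism from an affine scheme to $Z$ factors equivariantly through a
smooth morphism $\Spec A\to Z$. In particular, every fixed point in $Z(k)$ is the
image of a fixed point of an affine $G$-scheme that is smooth over $Z$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{T:main} to $Y=[Z/G]$ and $B=BG$.
\end{proof}

\subsection{Equivariant versal deformations}
Rim showed that the action of a linearly reductive automorphism group extends to
a formal miniversal deformation~\cite{Rim}. This can fail for non-reductive
groups~\cite{Doan}. It becomes true for all affine groups, and with an algebraic
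base, once minimality is dropped. We state this for polarized schemes.

\begin{corollary}
Let $(Z,L)$ be a polarized projective scheme over a field $k$ of characteristic
zero, and let $G=\Aut(Z,L)$. There are an affine $G$-scheme $S$ of finite type, a
fixed point $w\in S(k)$, and a $G$-equivariant flat family of polarized schemes
over $S$ that is versal at every point, and whose fiber over $w$ is $(Z,L)$ with
its natural action.
\end{corollary}
\begin{proof}
The stack $X$ of polarized projective schemes is algebraic, quasi-separated and
locally of finite type. Its stabilizers are affine. Corollary~\ref{C:local} gives
a smooth morphism $[S/G]\to X$, which is an equivariant family over $S$. Since
$G$ is smooth, $S\to X$ is smooth, so the family is versal.
\end{proof}


\end{document}
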